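\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{question}{Question}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\G}{\mathcal G}
\newcommand{\Hh}{\mathcal H}
\newcommand{\Rr}{\mathcal R}
\newcommand{\Bb}{\mathcal B}
\newcommand{\Ee}{\mathcal E}
\newcommand{\Cr}{C^*_{\mathrm r}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sat}{\operatorname{sat}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Cu}{\operatorname{Cu}}
\newcommand{\Tr}{\operatorname{Tr}}

\title{Strict Comparison and Pureness for Principal Groupoids}
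\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the reduced $C^*$-algebra of every principal ample groupoid with property~A has strict comparison, without assuming minimality, amenability or dynamical comparison. This covers all free actions of exact groups on totally disconnected spaces and all uniform Roe algebras of spaces with property~A. Allowing also finite-dimensional unit spaces, we show that the algebra is pure exactly if no orbit has an isolated point, and purely infinite exactly if no open set of units carries an invariant probability measure.
\end{abstract}

\section{Introduction}
The boundary methods of Kalantar and Kennedy \cite{KK} were carried over to \'etale groupoids by Borys \cite{Borys}, and led Kennedy, Kim, Li, Raum and Ursu \cite{KKLRU} to a characterisation of the intersection property. Once the ideals of a reduced groupoid $C^*$-algebra are understood, the next question is how its positive elements compare. Strict comparison is now known for all free minimal Cantor actions of amenable groups by Glasner and Liu \cite{GL}, and there are related results for minimal amenable ample groupoids \cite{ET,LMW}. Without amenability, the known proofs rely on the geometry of a group \cite{AGKP,OzPHP}. For example, Bell \cite{BellSelfless} treats strictly ergodic Cantor actions that have dynamical comparison, for groups with Ozawa's property PHP. Without minimality still less is known. Elliott, Li, Niu and Zhang \cite{ELNZ} study strict comparison in the uniform Roe algebra of an amenable group. R{\o}rdam--Sierakowski \cite{RS} and B\"onicke--Li \cite{BL} deduce pure infiniteness from the absence of traces, provided that the type semigroup is almost unperforated. Such dynamical hypotheses can fail for minimal Cantor actions of exact groups, as Boldrini and Prasad \cite{BP} showed.

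We prove that for principal groupoids all of these assumptions can be replaced by property~A, the coarse form of exactness. \emph{The reduced $C^*$-algebra of every principal ample groupoid with property~A has strict comparison} (Theorem~\ref{thm:unperforated}). It need not be simple, nuclear or separable. If a principal groupoid with property~A is ample, or second countable with finite-dimensional unit space, then \emph{its algebra is pure if and only if no orbit has an isolated point} (Theorem~\ref{thm:pure}). For free actions of exact groups on such spaces, this answers a question of Bell \cite[Question~2]{BellPure} and removes the hypothesis on the type semigroup from the theorem of R{\o}rdam and Sierakowski.

In Section~\ref{sec:sets} we compare compact open sets, using operators that are supported on graphs without short cycles. For general positive elements such an operator is only locally bounded below, and it may fail to be bounded below on a subspace of very spread out vectors. We capture this subspace in a small compact open set in Section~\ref{sec:ghosts}. The two results are combined to give strict comparison in Section~\ref{sec:comparison}, and we characterise pureness and pure infiniteness in Section~\ref{sec:pure}.

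\medskip\noindent\textbf{Remarks.}
Several ingredients adapt known ideas. Lemma~\ref{lem:local} is operator norm localisation, compare Sako \cite{Sako}. The splitting in Lemma~\ref{lem:tree} is modelled on Haagerup--Pisier \cite{HP} and Ozawa \cite{OzPHP}. Rounding a fractional matching by cancelling cycles is classical; see \cite{BBW} for matchings with slack in the measurable setting. The use of level sets in Section~\ref{sec:ghosts} follows an idea of Bilu and Linial \cite{BiLi}, and Lemma~\ref{lem:thin} is a general position argument of the kind used by Szab\'o \cite{Sz}. Our proof needs trivial isotropy. In particular, it does not decide whether all $C^*$-simple groups have strict comparison.

\section{Preliminaries}
Throughout, $\G$ is a \emph{principal} locally compact Hausdorff \'etale groupoid with unit space $X$, and $A=\Cr(\G)$. We write $(z,y)$ for the arrow with source $y$ and range $z$. The regular representations let $A$ act faithfully on $\ell^2(X)$, preserving $\ell^2(O)$ for each orbit $O$. We regard $a\in A$ as a matrix with entries $a(z,y)$, so that the conditional expectation is $E(a)(y)=a(y,y)$. For $a\geq0$ put $\Omega(a)=\{y\mid E(a)(y)>0\}$. The union of the orbits meeting $Y\subseteq X$ is denoted by $\sat(Y)$.

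Let $M(\G)$ be the possibly empty set of invariant Radon probability measures, and put $d_\mu(a)=\lim_n\mu(E(a^{1/n}))$ for $\mu\in M(\G)$. Let $\Rr_n$ be the full equivalence relation on $n\leq\infty$ points. Then $\G\times\Rr_n$ has $C^*$-algebra $M_n(A)$, or $A\otimes\mathcal K$ if $n=\infty$.

We write $\precsim$ for Cuntz subequivalence, and use the following standard facts without further mention. If $u\leq v$ are self-adjoint then $u_+\precsim v_+$. Hence $(a-\eps)_+\precsim b$ if $\|a-b\|\leq\eps$, and $(cac-\eps)_+\precsim(a-\eps)_+$ for a projection $c$. We have $a\precsim b$ if and only if for each $\eps>0$ there is $\eps'>0$ with $(a-\eps)_+\precsim(b-\eps')_+$. Moreover $a+b\precsim a\oplus b$, and for a positive contraction $g$,
\begin{equation}\label{eq:cut}
(a-\eps)_+\precsim\bigl((1-g)^{1/2}a(1-g)^{1/2}-\eps\bigr)_+\oplus g .
\end{equation}

In the Cuntz semigroup $\Cu(A)$, write $x<_sy$ if $(k+1)x\leq ky$ for some $k$. It is \emph{almost unperforated} if $x<_sy$ implies $x\leq y$. This is equivalent to \emph{strict comparison}: $x\leq y$ whenever $x\leq\infty y$ and $\lambda(x)<1$ for every functional $\lambda$ with $\lambda(y)=1$. See \cite[Section~3]{APTV}. It is \emph{almost divisible} if for $x'\ll x$ and $n\geq1$ there is $y$ with $ny\leq x$ and $x'\leq(n+1)y$. The algebra is \emph{pure} if both properties hold. We need the following case of the dimension reduction theorem of Antoine, Perera, Thiel and Vilalta.

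\begin{theorem}[{\cite[Theorem~C]{APTV}}]\label{thm:APTV}
A $C^*$-algebra is pure if its Cuntz semigroup has the following two properties: $x<_sy_0$ and $x<_sy_1$ imply $x\leq y_0+y_1$; and for $x'\ll x$ and $n\geq1$ there is $y$ with $ny\leq x$ and $x'\leq2(n+1)y$.
\end{theorem}

\begin{definition}
The groupoid $\G$ has \emph{property~A} if for every compact $S\subseteq\G$ and $\eps>0$ there are $N$ and a family of functions $\phi_i\colon X\to[0,1]$, each supported on at most $N$ points, such that $\sum_i\phi_i^2=1$ and $\sum_i|\phi_i(z)-\phi_i(y)|^2\leq\eps$ for all $(z,y)\in S$.
\end{definition}

No continuity is required, so this is just Yu's property~A, uniformly over the orbits. It holds for free actions of exact groups by \cite{OzExact}. It also holds if $\G$ is amenable: take $\phi_i(y)=g(y,i)$ on $r(S)\cup s(S)$ for a normalised, almost invariant $g\in C_c(\G)$, and point masses elsewhere. Property~A passes to open subgroupoids and to $\G\times\Rr_n$.

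\begin{lemma}\label{lem:local}
Let $\G$ have property~A. Given a compact $S\subseteq\G$ and $C,\eps>0$, there is $N$ with the following property. Let $h$ be a self-adjoint matrix supported in $S$ with entries bounded by $C$, and let $Y\subseteq X$. If $\langle h\psi,\psi\rangle\geq t\|\psi\|^2$ for all $\psi$ supported on at most $N$ points of $Y$, then $\langle h\psi,\psi\rangle\geq(t-\eps)\|\psi\|^2$ for all $\psi\in\ell^2(Y)$.
\end{lemma}
\begin{proof}
We have $\sum_i\langle h\phi_i\psi,\phi_i\psi\rangle\geq t\|\psi\|^2$. The matrix $h-\sum_i\phi_ih\phi_i$ has entries $\frac12h(z,y)\sum_i|\phi_i(z)-\phi_i(y)|^2$, and boundedly many of them are non-zero in each row and column. By the Schur test its norm is at most $\eps$ for suitable $\phi_i$.
\end{proof}

\begin{lemma}\label{lem:corner}
Let $\G$ have property~A, and let $a\in A_+$ and $\eps>0$. There is a compact $K_0\subseteq\Omega(a)$ such that $\|a-1_Ka1_K\|<\eps$ for every set $K\supseteq K_0$.
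\end{lemma}
\begin{proof}
Take a self-adjoint $a_0\in C_c(\G)$ within $\eps'$ of $a$, and $N$ from Lemma~\ref{lem:local} for $-a_0$ and $\eps'$. Put $K_0=\{E(a)\geq\eps'/N\}$. A compression of $a$ to $N$ points outside $K_0$ has trace at most $\eps'$. Hence the compression of $a$ to $X\setminus K_0$ has norm at most $4\eps'$. As $a\geq0$, this suffices when $\eps'$ is small.
\end{proof}

We also record a consequence of expanding a quadratic form. Let $h$ be self-adjoint with $\|h\|\leq C$, let $t>0$, and let $\psi'$ be the part of a vector $\psi$ outside a set $Z$. With $\Lambda=2C^2/t+C+t$,
\begin{equation}\label{eq:penalty}
\langle h\psi',\psi'\rangle\geq t\|\psi'\|^2\quad\Longrightarrow\quad\langle(h+\Lambda1_Z)\psi,\psi\rangle\geq\tfrac t2\|\psi\|^2 .
\end{equation}

For the rest of this section let $\G$ be ample and $X$ compact. A \emph{graph} is a compact open symmetric set $\Gamma\subseteq\G$ containing $X$. It has bounded degree and defines a path metric on $X$. If all orbits have at least $\theta$ points, then by compactness so do all components of some graph.

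Since $\G$ is principal, for each $R$ there is a finite clopen partition of $X$ into \emph{colours} such that distinct points of the same colour have distance greater than $R$. We will often go through the colours in order and let all points of the current colour act simultaneously. Each point follows a rule that depends only on locally constant data in a ball of bounded radius, and uses colours to break ties. The output is then locally constant. In this way every clopen set has a clopen subset which is maximal subject to its points having distance greater than $R$.

Suppose that all components of $\Gamma$ have at least $\theta$ points. Take such a maximal subset of $X$ for $R=2\theta$, assign each point to a nearest member, and subdivide the resulting classes. This gives a locally constant partition of $X$ into \emph{$\theta$-cells}, which are sets of diameter at most $4\theta$ with at least $\theta$ and fewer than $2\theta$ points.

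The next lemma is the method of conditional expectations.

\begin{lemma}\label{lem:derandom}
Attach to the points of $X$ independent finite-valued random variables with locally constant laws. For each $y$ let $B_y$ be an event of probability at most $\eps$ that depends, in a locally constant way, on the variables within distance $R$ of $y$. Then there is a locally constant choice of values for which the clopen set $Z=\{y\mid B_y\text{ occurs}\}$ satisfies $\mu(Z)\leq\eps$ for all $\mu\in M(\G)$.
\end{lemma}
\begin{proof}
Let $\Phi(y)$ be the probability of $B_y$ given the values fixed so far. Go through colours of separation greater than $2R$. Each point of the current colour picks a value that does not increase the sum of $\Phi$ over its $R$-ball. These balls are disjoint, so invariance of $\mu$ shows that $\mu(\Phi)$ does not increase. At the end $\Phi=1_Z$.
\end{proof}

\section{Comparison of Compact Open Sets}\label{sec:sets}
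In this section and the next, $\G$ is ample with property~A and $X$ is compact. We begin by turning an inequality of measures into a fractional matching.

\begin{lemma}\label{lem:plan}
Let $\alpha,\beta\in C(X)_+$ satisfy $\sat(\{\beta>0\})=X$ and $\mu(\alpha)<\mu(\beta)$ for all $\mu\in M(\G)$. Then there are $\delta>0$ and a locally constant $k\in C_c(\G)$ with $k\geq0$ such that
\[
\sum_zk(z,y)\beta(z)>1\quad\text{for all }y,\qquad\sum_yk(z,y)(\alpha(y)+\delta)<1\quad\text{for all }z.
\]
\end{lemma}
\begin{proof}
By compactness of $M(\G)$, the hypothesis still holds for $\alpha'=\alpha+\delta$ with some $\delta>0$. It suffices to find a continuous $k$. Denote the two sums by $u_k,v_k\in C(X)$. If no $k$ works, the Hahn--Banach theorem gives positive measures $\nu_1,\nu_2$, not both zero, with $\nu_1(u_k-1)+\nu_2(1-v_k)\leq0$ for all $k\geq0$. Taking $k=0$ gives $\nu_2(X)\leq\nu_1(X)$, so $\nu_1\neq0$. Scaling $k$ gives $\nu_1(u_k)\leq\nu_2(v_k)$.

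Put $\nu=\nu_1/\alpha'$. For a compact open bisection $B$, let $B_*\nu$ be the push-forward of $\nu|_{s(B)}$. Using functions $k$ supported on $B$, we find $\beta\cdot B_*\nu\leq\nu_2$. The family of all $B_*\nu$ is closed under push-forward, and finitely many translates of compact open subsets of $\{\beta>0\}$ cover $X$. So the family is dominated by a finite measure. Its supremum $\mu$ is invariant and satisfies $\mu\geq\nu$ and $\beta\mu\leq\nu_2$. Then $\mu(\beta)\leq\nu_2(X)\leq\nu_1(X)\leq\mu(\alpha')$, a contradiction.
\end{proof}

Given a graph $\Gamma$, call two points \emph{close} if their distance is at most two. A \emph{$\Gamma$-circuit} is a cyclic sequence of distinct arrows $e_1,\dots,e_{2m}$ with $m\geq1$, such that $e_{2i-1},e_{2i}$ have close sources and $e_{2i},e_{2i+1}$ have close ranges for all $i$. The arrows need not belong to $\Gamma$.

\begin{lemma}\label{lem:tree}
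Let $p,q\in A$ be positive contractions supported in $\Gamma$. Let $F\subseteq X$ be finite, and let $\Ee$ be a finite set of arrows with sources in $F$ that contains no $\Gamma$-circuit. Give the arrows weights $0<w_e\leq w$. Suppose that for all $y\in F$ and $z\in X$,
\[
\sum_{s(e)=y}w_e\,E(q)(r(e))\geq\beta_0\geq w,\qquad\sum_{r(e)=z}w_e\,E(p)(s(e))\leq\alpha_0,
\]
and that the corresponding sums of the weights alone are at most $C$. Let $x$ be the matrix with entry $\sqrt{w_e}$ at each $e\in\Ee$. Then all $\psi\in\ell^2(F)$ satisfy $\|x\psi\|\leq2\sqrt C\|\psi\|$ and
\[
\|q^{1/2}x\psi\|\geq\bigl(\sqrt{\beta_0-w}-\sqrt{\alpha_0}\bigr)\|\psi\|-\sqrt C\,\|(1-p)^{1/2}\psi\| .
\]
\end{lemma}
\begin{proof}
We claim that $\Ee=\Ee_+\sqcup\Ee_-$, where distinct arrows in $\Ee_+$ have ranges at distance at least two, and distinct arrows in $\Ee_-$ have sources at distance at least two. This is a $2$-satisfiability problem. Its implications are $(e,+)\Rightarrow(e',-)$ if $e\neq e'$ have ranges at distance at most one, and $(e,-)\Rightarrow(e',+)$ if the same holds for their sources. Such a problem is solvable if no chain of implications leads from a literal to its negation. A shortest such chain runs through arrows $e,e_1,\dots,e_{2m},e$ with the $e_i$ distinct. The relevant endpoints of $e_1$ and $e_{2m}$ are both within distance one of the same endpoint of $e$. So up to a cyclic shift the $e_i$ form a circuit, and the claim follows.

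Write $x=x_++x_-$ accordingly. The matrices $x_+^*x_+$, $x_+^*qx_+$, $x_-x_-^*$ and $x_-px_-^*$ are diagonal. Hence $\|x_\pm\|^2\leq C$ and $\|x_-p^{1/2}\|^2\leq\alpha_0$. Each point is the source of at most one arrow in $\Ee_-$, so $x_+^*qx_+\geq\beta_0-w$ on $\ell^2(F)$. Finally, $\psi=p\psi+(1-p)\psi$ gives $\|x_-\psi\|\leq\sqrt{\alpha_0}\|\psi\|+\sqrt C\|(1-p)^{1/2}\psi\|$.
\end{proof}

The following proposition asserts subequivalence in $A$ only, and not by means of bisections.

\begin{proposition}\label{prop:sets}
Let $Z,V\subseteq X$ be clopen with $\sat(V)=X$ and $10\mu(Z)<\mu(V)$ for all $\mu\in M(\G)$. Then $1_Z\precsim1_V$.
\end{proposition}
\begin{proof}
Lemma~\ref{lem:plan} gives, after normalising, locally constant weights $w_e\geq0$ on a compact open set $S$ of arrows from $Z$ to $V$, which sum to $1$ at each source and to at most $1/10$ at each range. Take $N$ from Lemma~\ref{lem:local} for $S^{-1}S$, $C=1$ and $\eps=1/5$.

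Regard the arrows of positive weight as a bipartite graph, with separate copies of $Z$ and $V$. Given a cycle, we may alternately add and subtract a constant along it until one weight vanishes. This preserves all the sums and shrinks the support. Go through sufficiently separated colours, and let each point cancel all cycles of length at most $2N$ through it. In the end there are no such cycles, and the weights are still locally constant.

Let $x\in C_c(\G)$ have entries $\sqrt{w_e}$. The arrows of positive weight leaving any $N$ points form a forest. Lemma~\ref{lem:tree}, with $\Gamma=X$ and $p=q=1$, gives $\|x\psi\|^2\geq(\sqrt{0.9}-\sqrt{0.1})^2\|\psi\|^2=\frac25\|\psi\|^2$ for $\psi$ supported on these points. By Lemma~\ref{lem:local}, $x^*1_Vx=x^*x\geq\frac151_Z$.
\end{proof}

\section{Operators with Small Diagonal}\label{sec:ghosts}
A positive element with tiny diagonal may well have norm one, like the projection onto the constant functions on a large expander. Property~A limits how tiny the diagonal can be, but the limit depends on the support of the element. In the next proposition the constants depend only on the number of non-zero entries in a row, and this independence is essential.

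\begin{proposition}\label{prop:ghost}
Given $D,C\geq1$, $0<\eps<1$ and a smooth function $f\colon[-C,C]\to[0,1]$, there are $\eta>0$ and $\theta\in\mathbb N$, independent of $\G$, with the following property. Suppose that all orbits of $\G$ have at least $\theta$ points. Let $h\in C_c(\G)$ be self-adjoint and locally constant, with $\|h\|\leq C$ and at most $D$ non-zero entries in each row. Suppose that $e=f(h)$ satisfies $E(e)\leq\eta$. Then there is a clopen set $Z$ with $\mu(Z)\leq\eps$ for all $\mu\in M(\G)$, such that $r\precsim1_Z$ for every $r\in A_+$ with $er=r$.
\end{proposition}
\begin{proof}
Let $n$ be large in terms of $D,C,\eps$ and $f$, and put
\[
\kappa=n^{-10},\quad\theta=n^2,\quad m=\lfloor\eps\theta/2\rfloor,\quad\eta=\frac{\kappa^2}{2\theta},\quad\Delta=2\theta(D+1)^n,\quad J=\lceil\log_2(80\theta\Delta)\rceil .
\]
Note that $\log\Delta$ and $J$ are $O(n)$. As $f$ is smooth, it is within $\kappa$ of a real polynomial $P$ of degree at most $n$. Put $e_0=P(h)$, so that $\|e-e_0\|\leq\kappa$ and $\|e_0\|\leq2$.

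Partition $X$ into $\theta$-cells, and write $\psi_c$ for the part of a vector $\psi$ in a cell $c$. Call cells $c,c'$ \emph{neighbours} if $c=c'$ or $1_ce_01_{c'}\neq0$. Each cell has at most $\Delta$ neighbours. A set of cells is \emph{linked} if it is connected under the relation of having a common neighbour. A given cell lies in at most $\Delta^{4\ell}$ linked sets of $\ell$ cells.

For a finite set $T$ of $|T|$ cells, the squared Hilbert--Schmidt norm of $1_Te$ is at most $2\theta\eta|T|=\kappa^2|T|$. So $1_Te_0$ has at most $|T|$ singular values greater than $2\kappa$. Let $W_T$ be the span of the corresponding left singular vectors. Then $\dim W_T\leq|T|$, and
\begin{equation}\label{eq:W}
\dist(1_Te_0\xi,W_T)\leq2\kappa\|\xi\|\qquad\text{for all }\xi\in\ell^2(X).
\end{equation}

\emph{A random compression.}
Let $Y$ be a clopen set with $m$ points in each cell, so that $\mu(Y)\leq\eps/2$. Let $G$ be the block diagonal matrix whose block $\ell^2(c)\to\ell^2(Y\cap c)$ consists of independent random signs. Then $\|G\|\leq\theta$. Let $\Phi_T$ be the set of vectors $\phi$ supported on $T$ with
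\[
1\leq\|\phi_c\|\leq2\quad\text{for all }c\in T,\qquad\dist(\phi,W_T)\leq\sqrt{|T|}/\theta .
\]
Call a finite linked set $T$ \emph{bad} if $\|G\phi\|\leq\sqrt{|T|}$ for some $\phi\in\Phi_T$.

Fix $\phi'\in\Phi_T$. The $m|T|$ coordinates of $G\phi'$ are independent, and by the Paley--Zygmund inequality each has modulus at least $1/2$ with probability at least $3/16$. By Hoeffding's inequality, $\|G\phi'\|\geq\sqrt{m|T|}/8$ except with probability $\exp(-m|T|/32)$. A volume estimate in $W_T$ shows that $\Phi_T$ has a $4\sqrt{|T|}/\theta$-net with at most $(5\theta)^{2|T|}$ elements. Since $\sqrt m/8-4>1$, the probability that a given cell lies in some bad set is at most
\[
\sum_{\ell\geq1}\bigl(\Delta^4(5\theta)^2\exp(-m/32)\bigr)^\ell\leq\eps/2 .
\]

Put $H=G^*G+2\theta^2(1-e_0)^2$. Its entries are bounded, and its support lies in a compact set, independently of the signs. Take $N$ from Lemma~\ref{lem:local} for these data and error $1/50$. By Lemma~\ref{lem:derandom} we can choose locally constant signs such that the union $Z_1$ of all bad sets with at most $N$ cells satisfies $\mu(Z_1)\leq\eps/2$ for all $\mu\in M(\G)$.

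\emph{A lower bound for $H$.}
Let $\psi$ be a unit vector supported on at most $N$ points outside $Z_1$. Say that a cell $c$ has \emph{level} $i$ if $2^i\leq\|\psi_c\|<2^{i+1}$. Call it \emph{regular} if no neighbour has level greater than $i+J$. An irregular cell $c$ has a neighbour $c'$ with $\|\psi_c\|\leq2^{-J}\|\psi_{c'}\|$. Hence the irregular cells carry at most $\Delta4^{-J}\leq1/2$ of $\|\psi\|^2$.

Split the regular cells of each level into maximal linked sets $T$. For $T$ of level $i$, let $\xi_T$ be the part of $\psi$ on those neighbours of $T$ which have level at least $i-J$. These levels lie in $[i-J,i+J]$, and a cell neighbours at most one $T$ of each level. Therefore $\sum_T\|\xi_T\|^2\leq2J+1$. The omitted neighbours have lower level, so
\[
\|1_ce_0(\psi-\xi_T)\|\leq2\sqrt\Delta\,2^{-J}\|\psi_c\|\qquad\text{for }c\in T.
\]
Together with \eqref{eq:W}, this gives
\[
\Bigl(\sum_T\dist(1_T\psi,W_T)^2\Bigr)^{1/2}\leq\|(1-e_0)\psi\|+2\sqrt\Delta\,2^{-J}+2\kappa\sqrt{2J+1}\leq\|(1-e_0)\psi\|+\frac1{20\theta}.
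\]
No $T$ is bad, because it has at most $N$ cells and lies outside $Z_1$. Applying this to $\phi=2^{-i}1_T\psi$, which has norm at most $2\sqrt{|T|}$, we obtain
\[
\|1_T\psi\|^2\leq4\theta^2\dist(1_T\psi,W_T)^2+4\|G1_T\psi\|^2 .
\]
Summing over $T$ yields $\frac12\leq8\theta^2\|(1-e_0)\psi\|^2+\frac1{50}+4\|G\psi\|^2$, that is, $\langle H\psi,\psi\rangle\geq\frac3{25}$.

By Lemma~\ref{lem:local} and \eqref{eq:penalty}, $H+\Lambda1_{Z_1}\geq1/20$ for some $\Lambda$. If $er=r$, then $r(1-e_0)^2r\leq\kappa^2r^2$. Since $2\theta^2\kappa^2<1/20$, we conclude that $r\precsim G^*G+1_{Z_1}$. The last element is Cuntz equivalent to $G'^*G'$ for $G'=G(1-1_{Z_1})+1_{Z_1}$, and $G'$ has range in $\ell^2(Y\cup Z_1)$. So $Z=Y\cup Z_1$ is as required.
\end{proof}

\section{Strict Comparison}\label{sec:comparison}
We first treat a compact unit space and an element whose diagonal meets every orbit. The general case will follow by passing to corners.

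\begin{theorem}\label{thm:core}
Let $\G$ be ample with property~A and $X$ compact. Let $a,b\in A_+$ satisfy $\sat(\Omega(b))=X$ and $d_\mu(a)<d_\mu(b)$ for all $\mu\in M(\G)$. Then $a\precsim b$.
\end{theorem}
\begin{proof}
Assume $\|b\|\leq1$, fix $\eps_0>0$, and put $p=\min(1,a/\eps_0)$. By compactness of $M(\G)$, some root $q=b^{1/n}$ satisfies $\mu(E(p))<\mu(E(q))$ for all $\mu$. Note that $\Omega(q)=\Omega(b)$. Lemma~\ref{lem:plan} gives a locally constant $k_0\geq0$ and constants $0<\delta<1$ and $C\geq1/\delta$ with
\[
\sum_zk_0(z,y)E(q)(z)\geq1+5\delta,\qquad\sum_yk_0(z,y)(E(p)(y)+2\delta)\leq1,\qquad\sum_zk_0(z,y)\leq C .
\]
Put $t=\sqrt{1+3\delta/2}-\sqrt{1+\delta}$. Choose a clopen $Q\subseteq\Omega(q)$ meeting every orbit, and $\kappa>0$ with
\[
3C\kappa\leq\delta,\qquad48C\kappa\leq t^2,\qquad2\kappa<\min\nolimits_QE(q).
\]
Let $p_0,q_0\in C_c(\G)$ be locally constant positive contractions within $\kappa$ of $p,q$. We have $(a-\eps_0)_+\precsim(p-1+\kappa)_+$ and $(q_0-\kappa)_+\precsim b$. So it suffices to prove
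\begin{equation}\label{eq:goal}
(p_0-1+2\kappa)_+\precsim(q_0-\kappa)_+ .
\end{equation}
Put $\alpha=E(p_0)+\delta$ and $\beta=E(q_0)$. For a kernel $k\geq0$, consider the conditions
\begin{equation}\tag{$*_j$}
\sum_zk(z,y)\beta(z)\geq1+j\delta,\qquad\sum_yk(z,y)\alpha(y)\leq1,\qquad\sum_zk(z,y)\leq C .
\end{equation}
The second one implies $\sum_yk(z,y)\leq C$. The kernel $k_0$ satisfies $(*_4)$.

Let $\Gamma$ be a graph that contains the supports of $p_0,q_0,k_0$ and joins every point to a point of $Q$. Let $D$ bound the size of its balls of radius one. From now on we work in the open subgroupoid generated by $\Gamma$. Two large integers $L$ and $\Theta$ will be fixed in Step~4, and no constant introduced before then depends on them. The components of $\Gamma$ with fewer than $\Theta$ points form a clopen invariant set. We prove \eqref{eq:goal} separately over this set and over its complement.

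\emph{Step 1: Small components.}
On a finite component $T$, condition $(*_4)$ gives $\sum_T\beta\geq\sum_T\alpha$, that is, $\Tr q_0\geq\Tr p_0+\delta|T|$. Hence, on $T$,
\[
\operatorname{rank}(p_0-1+2\kappa)_+\leq\Tr p_0+2\kappa|T|\leq\Tr q_0-\kappa|T|\leq\operatorname{rank}(q_0-\kappa)_+ .
\]
As the matrices are locally constant, \eqref{eq:goal} holds over the small components. We now restrict to the remaining components, and call the resulting groupoid $\Hh$.

\emph{Step 2: A reserve.}
Given a partition into $\theta$-cells with $\theta\leq\Theta$, let $c(y)$ be the cell of $y$. We can \emph{average} a kernel $k$ to
\[
k'(z,y)=\sum_{y'\in c(y)}k(z,y')\alpha(y')\Big/\sum_{y'\in c(y)}\alpha(y').
\]
This preserves $(*_j)$ and achieves $k'\leq1/(\delta\theta)$.

Average $k_0$ over $\theta_1$-cells, where $\theta_1=\lceil D/\delta^2\rceil$. The result joins points at distance at most $R=4\theta_1+1$. Let $V\subseteq Q$ be a maximal clopen set whose points have distance greater than $2R+2$. Let $V'$ be the set of points at distance at least two from $V$. Delete from the kernel all arrows whose range is not in $V'$. Each source loses at most $D$ arrows, so the new kernel $k_1$ satisfies $(*_3)$.

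Every point is within distance $2R+3$ of $V$. Hence $\mu(V)>20\eps$ for all $\mu\in M(\Hh)$, where $\eps=D^{-(2R+3)}/21$. Put $q'=1_{V'}q_01_{V'}$. The compression of $q_0$ to $V'\cup V$ is the orthogonal sum of $q'$ and $\beta1_V$, and $\beta>\kappa$ on $V$. Therefore
\begin{equation}\label{eq:reserve}
(q'-\kappa)_+\oplus1_V\precsim(q_0-\kappa)_+ .
\end{equation}

\emph{Step 3: A sparse set of arrows.}
Average $k_1$ over $\Theta$-cells to obtain $k_2$. For a large integer $M\leq\delta\Theta$, select each arrow $(z,y)$ independently with probability $Mk_2(z,y)$. Call a point $y$ \emph{defective} in each of the following cases.
\begin{enumerate}
\item More than $2CM$ selected arrows leave $y$, or the sum of $\beta/M$ over their ranges is less than $1+2\delta$.
\item A selected arrow leads from $y$ to a point $z$ such that more than $2CM$ selected arrows enter $z$, or the sum of $\alpha/M$ over their sources exceeds $1+\delta$.
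\item The point $y$ is the source of the first arrow of a $\Gamma$-circuit made of at most $L$ selected arrows.
\end{enumerate}
By $(*_3)$ and Bernstein's inequality, the first two cases have probability at most $O(M)\exp(-c_0M)$, with constants depending only on $\delta$ and $C$. For the second case, condition on the arrow being selected and sum over the arrows leaving $y$. Fix $M\geq4/\delta$ so that this probability is at most $\eps/2$.

For the third case, build the circuit one arrow at a time. Each arrow but the last contributes a factor of at most $CMD^2$ to the expected number of circuits. The last arrow has at most $D^4$ possible positions, each selected with probability at most $M/(\delta\Theta)$. So this case has probability at most $L(CMD^2)^LD^4M/(\delta\Theta)$, which is at most $\eps/2$ once $\Theta$ is large in terms of $L$.

By Lemma~\ref{lem:derandom} there is a locally constant selection whose set $Z_0$ of defective points satisfies $\mu(Z_0)\leq\eps$ for all $\mu\in M(\Hh)$. Let $x$ have entry $M^{-1/2}$ at each selected arrow with source outside $Z_0$. Then $x=1_{V'}x$.

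\emph{Step 4: The lower bound.}
Let $\psi$ be supported on at most $L/(2CM)$ points outside $Z_0$. The selected arrows leaving these points contain no circuit. Lemma~\ref{lem:tree} gives $\|x\psi\|^2\leq8C\|\psi\|^2$ and
\[
t\|\psi\|\leq\|q_0^{1/2}x\psi\|+\sqrt{2C}\,\|(1-p_0)^{1/2}\psi\| .
\]
So the element $g=x^*(q_0-\kappa)x+2C(1-2\kappa-p_0)$ satisfies
\[
\langle g\psi,\psi\rangle\geq(t^2/2-12C\kappa)\|\psi\|^2\geq\tfrac14t^2\|\psi\|^2 .
\]
We have $\|x\|\leq2C\sqrt M$ by the Schur test. Put $c=t^2/8$. By \eqref{eq:penalty} there is a constant $\Lambda$ such that every compression of $h=g+\Lambda1_{Z_0}$ to at most $L/(2CM)$ points is at least $c$. The norm of $h$, and the number of non-zero entries in each of its rows, are bounded by constants $C_h$ and $D_h$ that do not depend on $L$ or $\Theta$.

Choose a smooth $f\colon\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,c/2]$ and to $0$ on $[c,\infty)$. Take $\eta$ and $\theta$ from Proposition~\ref{prop:ghost} for $D_h,C_h,\eps,f$. Let $P$ be a polynomial, of degree $j$ say, within $\eta/2$ of $f$ on $[-C_h,C_h]$. We now fix $L\geq2CM(D_h+1)^j$, and then $\Theta\geq\max(\theta,\theta_1,M/\delta)$ as large as Step~3 requires.

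The entry $P(h)(y,y)$ does not change if $h$ is compressed to the at most $(D_h+1)^j$ points that its support joins to $y$ in at most $j$ steps. This compression has spectrum in $[c,C_h]$, where $|P|\leq\eta/2$. Hence $E(f(h))\leq\eta$. Proposition~\ref{prop:ghost} provides a clopen set $Z$ with $\mu(Z)\leq\eps$ for all $\mu\in M(\Hh)$ and $(c/2-h)_+\precsim1_Z$.

\emph{Step 5: Conclusion.}
Put $u=(p_0-1+2\kappa)_+$, so that $u(1-2\kappa-p_0)u\leq0$. Since $h+(c/2-h)_+\geq c/2$ and $x=1_{V'}x$,
\[
\tfrac c2u^2\leq ux^*(q'-\kappa)_+xu+\Lambda u1_{Z_0}u+u(c/2-h)_+u .
\]
Thus $u\precsim(q'-\kappa)_+\oplus1_{Z_0}\oplus1_Z$. Proposition~\ref{prop:sets}, applied to $\Hh\times\Rr_2$, gives $1_{Z_0}\oplus1_Z\precsim1_V$. Now \eqref{eq:goal} follows from \eqref{eq:reserve}.
\end{proof}

\begin{theorem}\label{thm:unperforated}
Let $\G$ be a principal ample groupoid with property~A. Then $\Cu(\Cr(\G))$ is almost unperforated, that is, $\Cr(\G)$ has strict comparison.
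\end{theorem}
\begin{proof}
Replacing $\G$ by $\G\times\Rr_\infty$, it suffices to consider $a,b\in A_+$ with $(k+1)[a]\leq k[b]$. If $b$ vanishes on $\ell^2(O)$ for an orbit $O$, then so does $a$. Hence $\Omega(a)\subseteq\sat(\Omega(b))$.

Fix $\eps>0$. By Lemma~\ref{lem:corner} there is a compact open $K_a\subseteq\Omega(a)$ such that $a_1=(1_{K_a}a1_{K_a}-\eps)_+$ satisfies $(a-2\eps)_+\precsim a_1\precsim(a-\eps)_+$. Choose $\eps'>0$ with $(k+1)[a_1]\leq k[(b-\eps')_+]$. Then choose a compact open $K_b\subseteq\Omega(b)$ with $K_a\subseteq\sat(K_b)$, such that $b_1=1_{K_b}b1_{K_b}$ is within $\eps'$ of $b$.

For $K=K_a\cup K_b$, we have $(k+1)[a_1]\leq k[b_1]$ in the corner $1_KA1_K=\Cr(\G|_K)$. The set $\Omega(b_1)=K_b$ meets every orbit of $\G|_K$. So $d_\mu(b_1)>0$, and hence $d_\mu(a_1)<d_\mu(b_1)$, for all $\mu\in M(\G|_K)$. Theorem~\ref{thm:core} gives $(a-2\eps)_+\precsim a_1\precsim b_1\precsim b$.
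\end{proof}

\begin{corollary}
The following $C^*$-algebras have strict comparison: the reduced crossed product of any free action of an exact discrete group on a totally disconnected locally compact Hausdorff space, and the uniform Roe algebra of any uniformly locally finite metric space with property~A.
\end{corollary}
\begin{proof}
The second algebra is the reduced $C^*$-algebra of the coarse groupoid, which is principal, ample and amenable \cite{STY}.
\end{proof}

Theorem~\ref{thm:unperforated} also applies to the boundary groupoid of \cite{Borys} when it has property~A and the hypotheses of \cite[Theorem~6.5]{Borys} hold, since it is then principal and ample.

\section{Pureness of Groupoid $C^*$-algebras}\label{sec:pure}
Throughout this section, except in the final remark and question, $\G$ has property~A. Comparison allows us to divide a positive element by dividing its diagonal.

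\begin{proposition}\label{prop:divide}
Let $\G$ be ample and $a\in A_+$. Suppose that the sum of $E(a)$ over each orbit is $0$ or $\infty$. For all $\eps>0$ and $n\geq1$ there is a compact open $U\subseteq\Omega(a)$ with $n[1_U]\leq[a]$ and $[(a-\eps)_+]\leq(n+1)[1_U]$.
\end{proposition}
\begin{proof}
Put $p=\min(1,a/\eps)$, and let $\kappa>0$ be small in terms of $n$. By Lemma~\ref{lem:corner} there is a compact open $K_1\subseteq\Omega(a)$ with $(a-\eps)_+\precsim r$, where $r=(1_{K_1}p1_{K_1}-1+\kappa)_+$.

By hypothesis and compactness, there are $R$ and a graph on a compact open set $K_2$, with $K_1\subseteq K_2\subseteq\Omega(a)$, such that $E(p)$ sums to at least $2/\kappa$ over the $R$-ball about each point of $K_1$. Choose a maximal clopen set of centres in $K_1$ at mutual distance greater than $2R$. Assign each point within distance $2R$ of a centre to a nearest one. The resulting classes partition a compact open set $K\supseteq K_1$, and each contains the $R$-ball about its centre.

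Choose a locally constant $f$ on $K$ with $(1-\kappa)E(p)\leq f\leq E(p)$. From each class $c$ take $\lfloor\sum_cf/(n+\frac12)\rfloor$ points, and let $U$ be the set of chosen points. It meets every class. As $\sum_cf\geq1/\kappa$, every $\mu\in M(\G|_K)$ satisfies
\[
(1-(n+1)\kappa)\,\mu(f)\leq(n+\tfrac12)\mu(U)\leq\mu(f).
\]
For small $\kappa$ it follows that $n\mu(U)<d_\mu(1_Kp1_K)$ and $d_\mu(r)\leq\mu(E(p))/(1-\kappa)<(n+1)\mu(U)$. Now apply Theorem~\ref{thm:core} twice to $\G|_K\times\Rr_{n+1}$.
\end{proof}

For the next three lemmas, assume that $\G$ is second countable, that $X$ has finite covering dimension $d$, and that no orbit has an isolated point. Thus an open set meets each orbit either not at all or infinitely often. Call a set \emph{thin} if it meets the orbits in a uniformly bounded number of points.

\begin{lemma}\label{lem:thin}
The relatively compact open sets with thin boundary form a basis of $X$.
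\end{lemma}
\begin{proof}
The $(d+1)$-tuples of distinct points in a common orbit are covered by countably many families $\{(\sigma_0y,\dots,\sigma_dy)\mid y\in L\}$. Here $L$ is compact, the $\sigma_i$ are given by bisections, and the sets $\sigma_i(L)$ are disjoint. For each family, consider the functions $f\in C_0(X,\mathbb R)$ for which $(f\sigma_0,\dots,f\sigma_d)$ omits the value $(1,\dots,1)$ on $L$. They form an open set. It is dense, because every map $L\to\mathbb R^{d+1}$ can be perturbed to omit a given value, and because the sets $\sigma_i(L)$ are disjoint. By Baire's theorem, for a dense set of $f$ the level set $\{f=1\}$ meets each orbit at most $d$ times. The corresponding sets $\{f>1\}$ form a basis.
\end{proof}

Let $\Bb$ be the Boolean ring of relatively compact subsets of $X$ with thin boundary, and let $\tilde X$ be its Stone space. The indicator functions of $\Bb$ generate an algebra containing $C_0(X)$, so there is a proper surjection $\tilde X\to X$. The groupoid $\G$ acts on $\tilde X$, and $\tilde\G=\G\ltimes\tilde X$ is principal and ample. Its orbits map bijectively onto those of $\G$, so it has property~A.

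The set $X$ is dense and invariant in $\tilde X$. So $\tilde A=\Cr(\tilde\G)$ acts faithfully on $\ell^2(X)$, and it contains $A$. The \emph{elementary} elements $v=\sum_{i=1}^lu_i1_{B_i}$, with $u_i\in C_c(\G)$ and $B_i\in\Bb$, are dense in $\tilde A$. We call the thin compact set $\bigcup_i\partial B_i$ a \emph{singular set} of $v$. If $f\in C_b(X)$ vanishes on it, then $vf\in C_c(\G)$.

\begin{lemma}\label{lem:absorb}
Let $b\in A_+$, and let $Z\subseteq\sat(\Omega(b))$ be thin and compact. There is a positive contraction $g\in C_c(X)$ with $g=1$ on $Z$ and $g\precsim b$ in $A$.
\end{lemma}
\begin{proof}
Choose an open $B\in\Bb$ with $\overline B\subseteq\Omega(b)$ and $Z\subseteq\sat(B)$. Put $t=\min_{\overline B}E(b)$, and take a self-adjoint $b_0\in C_c(\G)$ within $t/3$ of $b$. In $\tilde\G|_B$ choose a graph containing the support of $1_Bb_01_B$, and a maximal independent set $V_0\in\Bb$ for it. An orbit that meets $B$ does so infinitely often. It therefore meets $V_0$, and even the interior $V$ of $V_0$, infinitely often. For $f\in C_0(V)_+$ we have $fb_0f=f^2E(b_0)$. So $fbf\geq\frac t3f^2$, and $f\precsim b$.

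Suppose that $Z$ meets each orbit at most $M$ times, and put $J=M(d+1)^2+1$. Cover $Z$ by compact subsets $P_1,\dots,P_l$, with each point in at most $d+1$ of them. We may take them so small that there are maps $\sigma_{i1},\dots,\sigma_{iJ}$, given by bisections, which carry $P_i$ to disjoint subsets of $V$.

Inductively on $i$, we cover $P_i$ by compact subsets $P_{i1},\dots,P_{iJ}$, again with multiplicity at most $d+1$, such that each $\sigma_{ij}(P_{ij})$ misses the union $I$ of the images chosen for smaller $i$. This is possible because $I$ meets each orbit fewer than $J$ times, so the relatively open sets $P_i\setminus\sigma_{ij}^{-1}(I)$ cover $P_i$.

All the sets $\sigma_{ij}(P_{ij})$ are now disjoint. Hence the $P_{ij}$ have open neighbourhoods with disjoint images in $V$. Take $g=\sum g_{ij}$ for a partition of unity on $Z$ subordinate to these neighbourhoods. Then $g\precsim\bigoplus g_{ij}\sim\sum g_{ij}\circ\sigma_{ij}^{-1}\precsim b$.
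\end{proof}

\begin{lemma}\label{lem:descent}
Let $a,b'\in A_+$ with $\Omega(a)\subseteq\sat(\Omega(b'))$.
\begin{enumerate}
\item If $b\in A_+$ and $a\precsim b$ in $\tilde A$, then $a\precsim b\oplus b'$ in $A$.
\item Let $U\in\Bb$, let $Z'\supseteq\partial U$ be thin and compact, and let $c\in C_0(X)_+$ have $\Omega(c)=U\setminus Z'$. If $a\precsim1_U$ in $\tilde A$, then $a\precsim c\oplus b'$ in $A$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $Z'=\emptyset$ in the first case and $b=1_U$ in the second. Fix $\eps>0$. By Lemma~\ref{lem:corner} there are $K\in\Bb$ with $\overline K\subseteq\Omega(a)$ and an elementary $v=v1_K$ with $\|v^*bv-a\|<\eps$. Choose a thin compact set $Z\subseteq\overline K$ that contains a singular set of $v$ and the sources of all arrows in the support of $v$ with range in $Z'$. Lemma~\ref{lem:absorb} gives $g\precsim b'$ with $g=1$ on $Z$.

Then $x=v(1-g)^{1/2}$ lies in $C_c(\G)$, and $1_{Z'}x=0$. In the second case $1_Ux$ is therefore continuous and vanishes outside $r^{-1}(U\setminus Z')$, so $x^*bx\in A$ and $x^*bx\precsim c$. In both cases $x^*bx$ is within $\eps$ of $(1-g)^{1/2}a(1-g)^{1/2}$. Hence \eqref{eq:cut} gives $(a-\eps)_+\precsim x^*bx\oplus g$ in $A$.
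\end{proof}

\begin{theorem}\label{thm:pure}
Let $\G$ be a principal locally compact Hausdorff \'etale groupoid with property~A. Assume that $\G$ is ample, or that it is second countable with finite-dimensional unit space. Then the following are equivalent:
\begin{enumerate}
\item $\Cr(\G)$ is pure;
\item $\Cr(\G)$ is nowhere scattered, that is, no quotient has a non-zero elementary ideal;
\item no orbit of $\G$ has an isolated point.
\end{enumerate}
\end{theorem}
\begin{proof}
If some $a\in A_+$ has rank one in a representation, then $[a]$ is not almost divisible for $n=2$. So (1) implies (2). If an orbit $O$ has an isolated point, then some function in $C_c(X)$ has rank one on $\ell^2(O)$. So (2) implies (3).

Assume (3), which also holds for $\G\times\Rr_\infty$. We may therefore represent all Cuntz classes by elements of $A_+$. Each $a\in A_+$ satisfies the hypothesis of Proposition~\ref{prop:divide}, since an orbit that meets $\{E(a)>t\}$ does so infinitely often. In the ample case, $A$ is thus pure by that proposition and Theorem~\ref{thm:unperforated}.

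In the finite-dimensional case we check the conditions of Theorem~\ref{thm:APTV}. If $[a]<_s[b]$ and $[a]<_s[b']$, then $a\precsim b$ in $\tilde A$ by Theorem~\ref{thm:unperforated}. Lemma~\ref{lem:descent} gives $[a]\leq[b]+[b']$ in $\Cu(A)$.

It remains to show that for $a\in A_+$, $\eps>0$ and $n\geq1$ there is $c\in C_0(X)_+$ with
\begin{equation}\label{eq:divide}
n[c]\leq[a]\qquad\text{and}\qquad[(a-\eps)_+]\leq(n+2)[c].
\end{equation}
Proposition~\ref{prop:divide} for $\tilde\G$ gives $U\in\Bb$ with $n[1_U]\leq[a]$ and $[(a-\eps)_+]\leq(n+1)[1_U]$ in $\Cu(\tilde A)$. Choose elementary $v_i=v_i1_U$ with $(v_i^*av_j)_{i,j\leq n}\geq\frac121_U\otimes1_n$. Let $Z'$ be the union of $\partial U$ and singular sets of the $v_i$, and take $c\in C_0(X)_+$ with $\Omega(c)=U\setminus Z'$. Then $v_ic\in A$, so $n[c]\leq[a]$ in $\Cu(A)$.

If an orbit $O$ meets $\Omega((a-\eps)_+)$, then $(a-\eps)_+$ has infinite rank on $\ell^2(O)$. So $O\cap U$ is infinite, and $O$ meets $\Omega(c)$. The second part of Lemma~\ref{lem:descent}, applied to $\G\times\Rr_{n+1}$ with $b'=c$, completes the proof of \eqref{eq:divide}.
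\end{proof}

\begin{corollary}\label{cor:infinite}
For $\G$ as in Theorem~\ref{thm:pure}, the algebra $\Cr(\G)$ is purely infinite if and only if no open set $W\subseteq X$ carries a $\G|_W$-invariant Radon probability measure.
\end{corollary}
\begin{proof}
By \cite[Theorem~4.16]{KR}, pure infiniteness means that $2[a]\leq[a]$ for all $a\in A_+$. An invariant probability measure on $W$ gives a tracial state on the hereditary subalgebra $\Cr(\G|_W)$, which excludes this.

Suppose that there is no such measure. An isolated point of an orbit would provide an invariant point mass, so $A$ is pure. Let $c\in C_0(X)_+$. A functional $\lambda$ with $\lambda([c])=1$ comes from a quasitrace, which would restrict to an invariant probability measure on $\Omega(c)$. So there is no such functional, and strict comparison gives $6[c]\leq[c]$. Now \eqref{eq:divide} with $n=1$, which also holds in the ample case, yields $2[(a-\eps)_+]\leq6[c]\leq[a]$ for all $a\in A_+$ and $\eps>0$.
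\end{proof}

\begin{corollary}
Let a countable exact group $G$ act freely on a second countable, finite-dimensional, locally compact Hausdorff space $X$. Then $C_0(X)\rtimes_{\mathrm r}G$ is pure if and only if no orbit has an isolated point. It is purely infinite if and only if no open subset of $X$ carries a probability measure that is invariant under the restricted partial action.
\end{corollary}

\begin{remark}
Finite-dimensionality cannot be omitted from Theorem~\ref{thm:pure}, by the minimal homeomorphisms of Giol and Kerr \cite{GK}. Neither can property~A, as the following example shows.

Let $\G_0$ be the principal ample groupoid that Alekseev and Finn-Sell \cite{AFS} associate with $G=\mathrm{SL}_3(\mathbb Z)$ and its congruence subgroups $G_n$ of level $2^n$. It consists of the full relations on the sets $G/G_n$, together with the action of $G$ on their inverse limit. Let $\Rr$ be the tail relation on the Cantor set $Y$. Let $\G\subseteq\G_0\times\Rr$ be the open subgroupoid of pairs $(\gamma,\rho)$ in which $\gamma$ lies over some $G/G_n$ or $\rho$ is a unit. No orbit of $\G$ has an isolated point.

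Let $I\subseteq A$ be the ideal generated by the parts over the sets $G/G_n$, so that $A=\Cr(\G_0)\otimes C(Y)+I$. The Kazhdan projection of $G$ defines $P\in\Cr(\G_0)$, which has rank one on each $G/G_n$ and vanishes on the other orbits. Hence $P\notin I$, and $PAP/PIP$ is commutative. So $P$ has rank one in some representation of $A$, and $A$ is not pure.
\end{remark}

\begin{question}
Does Theorem~\ref{thm:unperforated} remain true for ample groupoids whose source fibres have property~A uniformly and whose isotropy groups are all $C^*$-simple? When there is a single unit, this is the open problem of strict comparison for exact $C^*$-simple groups.
\end{question}

\end{document}
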